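\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{procedure}{Algorithm}

\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\RN}{\mathsf{RN}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\E}{\mathbb E}

\title{Characterizing the Testable Properties of Minor-Free Graphs\\ under the Random-Neighbor Oracle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We characterize the properties of planar graphs that are testable with \emph{two-sided error} and a constant number of queries in the \emph{random-neighbor model}. No bound on the degrees is assumed, and the result holds for every class that excludes a fixed minor. A property is testable if and only if it is \emph{scale-invariant}: roughly, it does not separate two graphs obtained from one finite template by repeating its parts in the same proportions. Previously, characterizations were known for one-sided error, by Czumaj and Sohler~\cite{CS19}, and for bounded degree, where Newman and Sohler~\cite{NS13} showed that every property is testable.

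The main step is a structure theorem. Two large minor-free graphs that look alike to a constant-query algorithm are, up to a few edits, blow-ups of a common template of bounded size. The converse also holds.
\end{abstract}

\section{Introduction}

A \emph{property tester} reads a small random part of its input and decides whether the input has a property or is far from having it~\cite{RS96,GGR98}. For each way of accessing a graph, the basic question is which properties can be tested with a number of queries that does not depend on the size of the graph.

In the \emph{dense graph model} this question has been answered. Alon and Shapira~\cite{AS08} treated natural \emph{one-sided} testers, which always accept a graph with the property. Alon, Fischer, Newman, and Shapira~\cite{AFNS09} treated \emph{two-sided} testers. They showed that a property is testable exactly when it can be reduced to having one of boundedly many Szemer\'edi partitions.

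In the \emph{bounded-degree model}~\cite{GR02}, the answer is known for planar inputs, and more generally for inputs that exclude a fixed minor. Building on~\cite{BSS10,HKNO09}, Newman and Sohler~\cite{NS13} proved that the local statistics of such a graph determine it up to a few edits. Hence every property of these graphs is testable.

Without a degree bound this fails. Kusumoto and Yoshida~\cite{KY14} showed that testing isomorphism of forests needs $\Omega(\sqrt{\log n})$ queries, even when degrees can be queried. They also tested every property of forests with $\operatorname{poly}(\log n)$ queries, and Babu, Khoury, and Newman~\cite{BKN16} extended this bound to outerplanar graphs.

Constant-query testers for unbounded degrees have mostly been studied in the \emph{random-neighbor model}, in which a query at a vertex reveals one uniformly chosen neighbor. Czumaj, Monemizadeh, Onak, and Sohler~\cite{CMOS11} tested bipartiteness of planar graphs. Czumaj and Sohler~\cite{CS19} then characterized the properties of minor-free graphs that are testable with one-sided error: they are those that reduce to testing for finitely many forbidden subgraphs. Esperet and Norin~\cite{EN22} showed that all monotone properties are of this kind. Lachish, Levi, Newman, and Reidl~\cite{LLNR26} gave a one-sided characterization for graphs of bounded degeneracy.

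For two-sided error, no characterization has been available, even for planar graphs. Levi and Shoshan~\cite{LS21} raised the question of what two-sided error adds to the theorem of Czumaj and Sohler, and gave a tester for Hamiltonicity. Recently, Peng and Yu~\cite{PY26} showed that induced-subgraph freeness is testable on outerplanar graphs, and that two-sided error is needed for this.

A one-sided tester only looks for a forbidden subgraph, whereas a two-sided tester can use any statistic of its samples. A characterization must therefore describe everything that these statistics reveal. They reveal the degree of a low-degree vertex, and the ratio between two comparable high degrees when the two vertices have many common neighbors. They do not reveal whether the stars of a star forest have $n^{1/3}$ or $n^{1/2}$ leaves. We show that absolute scale of this kind is the only information that is lost.

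\subsection{Our Contributions}

Our characterization uses the following finite descriptions of large graphs. Two nodes of a rooted tree are \emph{comparable} if they are equal or one is an ancestor of the other.

\begin{definition}[Templates and blow-ups]\label{def:template}
A \emph{template} $\tau$ consists of a finite graph $H$, a rooted tree $R$, a partition of $V(H)$ into nonempty \emph{bags} $B_a$ indexed by the nodes of $R$, and a positive rational \emph{weight} $w(a)$ for each non-root node. The ends of every edge of $H$ lie in bags of comparable nodes. The weights of the children of every non-leaf node sum to one.

To form a \emph{blow-up} of $\tau$, take one copy of the root of $R$. Recursively, below each copy of a node $a$, put any number of copies of each child of $a$. Each copy of $a$ carries its own copy of $B_a$. Copies of $u,v\in V(H)$ are adjacent exactly when $uv\in E(H)$ and they are carried by comparable node copies.

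Let $|x|$ be the number of vertices carried by a node copy $x$ and its descendants. The graph is a \emph{$k$-blow-up} if every copy $x$ of a non-leaf node $a$ satisfies:
\begin{enumerate}
\item every child $y$ of $x$ has $|y|\le |x|/k$;
\item for every child $b$ of $a$, the children $y$ of $x$ that are copies of $b$ satisfy $\bigl|\sum_y|y|/|x|-w(b)\bigr|\le1/k$.
\end{enumerate}
\end{definition}

Thus a template fixes proportions, but it does not fix the number or the sizes of the repeated parts. For example, $K_{2,N}$ is a blow-up of a template with two vertices in the root bag and one vertex in a child bag. A forest of many large stars, together with one isolated vertex, is a blow-up of a template whose tree is a path with three nodes. The sizes of the stars may vary freely.

An $n$-vertex graph is \emph{$\delta$-near} a graph $J$ if at most $\delta n$ insertions and deletions of edges or isolated vertices turn it into a copy of $J$. It is \emph{$\eps$-far} from a property $\cP$ if more than $\eps n$ edge insertions and deletions are needed to obtain $\cP$. Throughout, $\cC$ is any isomorphism-closed class of $K_t$-minor-free graphs, for a fixed $t\ge3$, and the input is promised to lie in $\cC$. The edited graph need not lie in $\cC$. To require this, replace $\cP$ by $\cP\cap\cC$.

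\begin{definition}[Scale invariance]
A property $\cP$ is \emph{scale-invariant on $\cC$} if for every $\eps>0$ there is $\delta>0$ such that every template $\tau$ has an integer $k$ with the following property. Let $G,G'\in\cC$ have the same number $n\ge k$ of vertices, and let each be $\delta$-near some $k$-blow-up of $\tau$. If $G\in\cP$, then $G'$ is not $\eps$-far from $\cP$.
\end{definition}

\begin{theorem}[Characterization]\label{thm:main}
A graph property is testable on $\cC$ with two-sided error and a constant number of random-neighbor queries if and only if it is scale-invariant on $\cC$.
\end{theorem}

Theorem~\ref{thm:main} follows from a description of the pairs of graphs that a tester cannot tell apart. Let $\Delta_q(G,G')$ be the largest advantage with which $q$ random-vertex and random-neighbor queries distinguish $G$ from $G'$, ignoring vertex names. Section~\ref{sec:pre} gives the formal definition.

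\begin{theorem}[Structure of indistinguishable graphs]\label{thm:structure}
\leavevmode
\begin{enumerate}
\item[(a)] For all $q$ and $\eta>0$ there is $\delta>0$ such that every template $\tau$ has an integer $k$ with the following property. If $G$ and $G'$ are each $\delta$-near a $k$-blow-up of $\tau$, then $\Delta_q(G,G')\le\eta$.
\item[(b)] For every $\delta\in(0,1)$ and every function $\kappa$ from templates to positive integers, there are an integer $q$ and a finite set $\mathcal T$ of templates with the following property. If $G$ and $G'$ are $K_t$-minor-free, have at least $q$ vertices, and satisfy $\Delta_q(G,G')\le1/q$, then there is $\tau\in\mathcal T$ such that each of them is $\delta$-near a $\kappa(\tau)$-blow-up of $\tau$.
\end{enumerate}
\end{theorem}

With $G=G'$, part (b) is a regularity lemma: every large minor-free graph is near a blow-up of a template of bounded size. Part (a) is the matching counting lemma. The full statement of (b) is the counterpart, for arbitrary degrees, of the structure theorem of Newman and Sohler.

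The criterion can be checked without reference to algorithms. The two star forests mentioned above show that having maximum degree at most $n^{1/3}$ is not scale-invariant. In the positive direction we obtain a sparse analogue of the partition testers of~\cite{GGR98}. It includes the property of having a bisection with at most $\alpha n$ crossing edges.

\begin{corollary}[Partition properties]\label{cor:partition}
Fix positive numbers $\sigma_1,\dots,\sigma_r$ with sum one, and numbers $\alpha_{ij}\in[0,\infty]$ for $i\le j$. The following property is testable on $\cC$ with a constant number of random-neighbor queries: the vertex set has a partition $V_1,\dots,V_r$ with $\bigl||V_i|-\sigma_in\bigr|\le1$ and with at most $\alpha_{ij}n$ edges between $V_i$ and $V_j$ (inside $V_i$ if $i=j$).
\end{corollary}

As in~\cite{AFNS09,NS13}, the decision rule of a tester may depend on $n$ in an arbitrary way. Our proof uses compactness and gives no explicit query bound. It concerns the random-neighbor model only, and we do not characterize testers that can read exact degrees.

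\subsection{Proof overview and main ideas}

Our starting point is the method of Peng and Yu~\cite{PY26}. They use a locally computable decomposition of an outerplanar graph, refining that of~\cite{BKN16}, in which each component is induced and has at most one high-degree root. They then assemble a forbidden subgraph from branches that are sampled independently at the root. We iterate this picture and use it for a different purpose. If samples at a root return independent branches, then they reveal the proportions of the branches and hide their number.

\paragraph*{The decomposition.}
As noted in~\cite{PY26}, the graph $K_{2,N}$ shows that the high-degree vertices of a planar graph cannot be put into separate components. We ask only that every cluster be well connected to one root. We then remove a bounded connected \emph{core} around the root and decompose the rest of the cluster again. The clusters come from star contractions, in the style of~\cite{CHW08,LR15}. The cores play the role of the connected parts in the cop decompositions of~\cite{And86,AGGNT14}.

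The difficulty is to bound the depth of this recursion, because every step cuts new edges. We use $t$ different accuracies in a nested schedule. If many vertices survived the whole schedule, we would find $t$ pairwise adjacent cores, and hence a $K_t$ minor. The outcome is a subgraph of bounded treedepth. The existence of such a subgraph is known~\cite{DS20,EN22}. We need to compute it by random-neighbor queries, so that indistinguishable graphs receive indistinguishable decompositions.

\paragraph*{Trees of bounded height.}
The decomposition encodes most of the graph by a labelled tree of bounded height. The \emph{type} of a tree records the relative sizes and the types of its branches, and it can be estimated by sampling. This notion is in the spirit of Kingman's paintbox~\cite{Kin78}, of iterated degree measures~\cite{GR22}, and of the limits of bounded-height trees in~\cite{NO20}. We prove that all trees with type close to a given point can be trimmed to blow-ups of one template. Branches of non-negligible size are absorbed into the root bag, and the others become repeated parts.

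\paragraph*{Organization.}
Section~\ref{sec:pre} defines the access model and proves two facts about $\Delta_q$. Section~\ref{sec:decomp} gives the decomposition and the local access to it. Section~\ref{sec:trees} treats trees of bounded height. Section~\ref{sec:main} proves Theorems~\ref{thm:main} and~\ref{thm:structure}. Appendix~\ref{app:decomp} counts the edges lost in the decomposition, and Appendix~\ref{app:partition} proves Corollary~\ref{cor:partition}.

\section{Preliminaries and access models}\label{sec:pre}

This section reduces testability to a statement about $\Delta_q$ and shows that $\Delta_q$ is insensitive to a few edits.

Graphs are finite and simple. The input $G$ has $n$ vertices and $m$ edges, and degrees always refer to $G$. We write $\vol(S):=\sum_{v\in S}\deg(v)$, and $e(S,S')$ for the number of edges between disjoint sets $S$ and $S'$. By Mader's theorem~\cite{Mad67}, there is $d=d(t)\ge1$ such that every $K_t$-minor-free graph has a vertex of degree at most $d$. Hence $m\le dn$, and every minor of $G$ can be oriented with out-degrees at most $d$. Distances between distributions are total variation distances unless stated otherwise.

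\paragraph{Query access.}
The query $\RN(v)$ returns a uniform neighbor of $v$, independently of all other queries, or $\perp$ if $v$ is isolated. A tester knows $n$ and $\eps$ and may query any vertex. With probability at least $2/3$ it must accept $G\in\cC\cap\cP$, and with probability at least $2/3$ it must reject $G\in\cC$ that is $\eps$-far from $\cP$. The property is \emph{testable} if the number of queries is bounded independently of $n$.

We use the \emph{threshold-list recovery} of~\cite{PY26}, a consequence of the coupon-collector bound. With $\lceil(\theta+1)\ln((\theta+1)/\eta)\rceil$ queries at $v$, one can decide whether $\deg(v)\le\theta$, and if so list all neighbors of $v$, with error probability at most $\eta$.

\paragraph{Explorers.}
An \emph{explorer} is an algorithm with two operations: receive a uniform vertex, and apply $\RN$ to a vertex received earlier. It sees only which answers are $\perp$ and which received vertices are equal. There are finitely many deterministic explorers with $q$ operations, each with finitely many transcripts. Let $\Delta_q(G,G')$ be the maximum, over these explorers, of the distance between the transcript distributions on $G$ and on $G'$. This is a pseudometric, nondecreasing in $q$. It also bounds the distance between the outputs of any randomized explorer with $q$ operations.

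The first lemma is standard; compare~\cite[Proposition 2.1]{BSS10} and~\cite{CS19,CFPS20}.

\begin{lemma}[Testability and $\Delta_q$]\label{lem:criterion}
$\cP$ is testable on $\cC$ if and only if for every $\eps>0$ there are $q$ and $n_0$ such that $\Delta_q(G,G')\ge1/q$ whenever $G,G'\in\cC$ have the same number $n\ge n_0$ of vertices, $G\in\cP$, and $G'$ is $\eps$-far from $\cP$.
\end{lemma}

\begin{proof}
Take a tester with $q_0$ queries. An explorer can run it on a uniformly random relabelling of the input. When the tester names a new vertex, the explorer draws a uniform vertex and gives it that name. When $\RN$ returns a new vertex, the explorer gives it a random unused name. This fails only if a drawn vertex was seen before, which has probability $O(q_0^2/n)$. So $\Delta_{2q_0}(G,G')\ge1/4$ for large $n$, and we take $q:=\max\{2q_0,4\}$.

Conversely, run every deterministic explorer with $q$ operations often enough to estimate all transcript distributions within $1/(3q)$, with probability at least $2/3$. Accept if some $n$-vertex member of $\cC\cap\cP$ is within $1/(3q)$ of all the estimates. When the estimates are accurate, this answer is correct. If $n<n_0$, recover the whole graph instead.
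\end{proof}

\begin{lemma}[Few edits are invisible]\label{lem:edits}
If $G$ is $\delta$-near $J$, then $\Delta_q(G,J)\le 5q4^q\delta$.
\end{lemma}

\begin{proof}
In a run on $G$, the probability that $v$ is received in the first $i$ operations is at most $a_i(1+\deg v)/n$, where $a_0=0$ and $a_{i+1}=3a_i+1$. Indeed, operation $i+1$ returns $v$ with probability at most
\[
\frac1n+\sum_{u\sim v}\frac{a_i(1+\deg u)}{n\deg u}\le\frac{1+2a_i\deg v}{n}.
\]
Note that $a_q\le4^q$.

Now couple the runs on $G$ and $J$. A uniform vertex differs with probability at most $\delta$. If $r(u)$ edited edges are incident with $u$, then $\RN(u)$ differs with probability at most $2r(u)/(1+\deg u)$. Since $\sum_ur(u)\le2\delta n$, each operation is the first to differ with probability at most $\delta+4\cdot4^q\delta$.
\end{proof}

\section{Decomposing the graph into nested rooted clusters}\label{sec:decomp}

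This section encodes most of a minor-free graph by a labelled tree of bounded height. The structural result is Lemma~\ref{lem:decomp}. The algorithmic result is Lemma~\ref{lem:local}, which lets an explorer sample from this tree. We first describe the clustering used in one step.

\subsection{Rooted clusters}

A \emph{cluster} is a set $C$ of non-isolated vertices with a \emph{root} $r\in C$. It is \emph{$\Lambda$-rooted} if every $v\in C$ has a random \emph{route} $P_v$, which is a walk in $G[C]$ from $v$ to $r$ of length at most $\Lambda$, such that every edge $e$ has \emph{load}
\[
\sum_{v\in C}\deg(v)\,\E[\text{number of traversals of $e$ by $P_v$}]\le\Lambda .
\]
The \emph{lazy walk in $C$} stays put with probability $1/2$. Otherwise it calls $\RN$ and moves if the answer lies in $C$. It is reversible with stationary distribution $\pi_C(v):=\deg(v)/\vol(C)$.

\begin{lemma}[Sampling from the root]\label{lem:mix}
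If $C$ is $\Lambda$-rooted and $\Lambda\ge1$, then after $\ell(\Lambda,\eta):=\lceil2\Lambda^2\ln(\Lambda/\eta)\rceil$ steps the lazy walk from $r$ is within distance $\eta$ of $\pi_C$.
\end{lemma}

\begin{proof}
Every route from a vertex other than $r$ uses an edge at $r$. Thus $\vol(C\setminus\{r\})\le\Lambda\deg(r)$, and $\pi_C(r)\ge1/(\Lambda+1)$. For $f:C\to\mathbb R$, the Cauchy--Schwarz inequality along the routes gives
\[
\sum_{v\in C}\deg(v)(f(v)-f(r))^2\le\Lambda^2\sum_{uv\in E(G[C])}(f(u)-f(v))^2 .
\]
The Dirichlet form of the walk is the last sum divided by $2\vol(C)$. So the spectral gap is at least $1/(2\Lambda^2)$. The distance after $\ell$ steps is at most $\frac12\pi_C(r)^{-1/2}e^{-\ell/(2\Lambda^2)}\le\Lambda e^{-\ell/(2\Lambda^2)}$.
\end{proof}

\begin{procedure}[\textbf{Cluster}]
The input is a family of disjoint sets of non-isolated vertices, called \emph{regions}, and an accuracy $\xi\in(0,1)$. Put $\gamma:=\xi/(8d)$ and $L:=\lceil4d\ln(2/\xi)\rceil$. Start with singleton clusters and perform $L$ rounds.
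\begin{enumerate}
\item Each cluster $Y$ independently draws a fair coin, a uniform shift $u_Y\in[0,1)$, and a uniform priority in $[0,1)$.
\item For every other cluster $Z$ in the same region, put $x(Y,Z):=e(Y,Z)/(\gamma\vol(Y))$. The \emph{score} of $Z$ for $Y$ is $\lfloor x(Y,Z)+u_Y\rfloor$. If some score is at least $2$, the \emph{target} of $Y$ is the cluster of highest score, with ties broken by priority.
\item Every cluster with tails whose target has heads joins that target. The merged cluster keeps the root of the target.
\end{enumerate}
\end{procedure}

An edge is \emph{cut} if it joins two clusters of the same region. Put $\Lambda(\xi):=\lceil(4/\gamma)^L\rceil$.

\begin{lemma}[One clustering step]\label{lem:cluster}
All clusters in all rounds are $\Lambda(\xi)$-rooted. The expected number of cut edges at the end is at most $\xi m$.
\end{lemma}

\begin{proof}
Singletons are $1$-rooted. Suppose that all clusters are $\Lambda$-rooted before a round, and let $Y$ join $Z$. Its score is at least $2$, so $e(Y,Z)>\gamma\vol(Y)$. Route $v\in Y$ as follows: take $P_v$, choose a uniform edge $yz$ between $Y$ and $Z$, take $P_y$ backwards, cross $yz$, and take $P_z$. The length is at most $3\Lambda+1$. Each edge $yz$ receives load at most $1/\gamma$. Hence the old route of any vertex $y$ is used with additional weight at most $\deg(y)/\gamma$, and all loads are at most $\Lambda+\Lambda/\gamma$. The new clusters are therefore $(4\Lambda/\gamma)$-rooted.

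Let $W$ be the number of cut edges before a round. Let $M(Y)$ be the maximum of $e(Y,Z)$ over the other clusters $Z$ of the region, or zero if there is none. Clusters are connected, so contracting them gives a minor of $G$. Orienting this minor shows that $W\le d\sum_YM(Y)$.

If $Y$ has a target $Z$, then $e(Y,Z)\ge M(Y)-\gamma\vol(Y)$, and $Y$ joins $Z$ with probability $1/4$. If $Y$ has no target, then $M(Y)<2\gamma\vol(Y)$. Different joining clusters absorb different cut edges. The expected decrease of $W$ is thus at least
\[
\frac14\sum_Y\bigl(M(Y)-2\gamma\vol(Y)\bigr)\ge\frac W{4d}-\gamma m .
\]
After $L$ rounds, $\E W\le(1-\frac1{4d})^Lm+4d\gamma m\le\xi m$.
\end{proof}

\subsection{The nested decomposition}

\paragraph*{Parameter setting.}
Fix $\delta\in(0,1)$. Put $N_1:=1$ and, for $j=1,\dots,t$,
\[
\xi_j:=\frac{\delta}{8tdN_j^2},\qquad \Lambda_j:=\Lambda(\xi_j),\qquad N_{j+1}:=N_j\Lambda_j .
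\]
Then $2\le\Lambda_1\le\dots\le\Lambda_t$. A \emph{block of level $t$} is a single step of level $t$. For $j<t$, a \emph{block of level $j$} is one step of level $j$ followed by $\Lambda_j$ blocks of level $j+1$. The \emph{schedule} is one block of level $1$. It has $N_j$ steps of level $j$, and $N:=N_1+\dots+N_t$ steps in all. Put $\mu:=\xi_t/(2N)$.

\begin{procedure}[\textbf{Decompose}]
Start with one region, consisting of all non-isolated vertices. For each step of the schedule, of level $j$ say, do the following.
\begin{enumerate}
\item Apply \textbf{Cluster} to the current regions with accuracy $\xi_j$.
\item In each resulting cluster $C$, run $\lceil(2/\mu)\ln(1/\mu)\rceil$ independent lazy walks of length $\ell(\Lambda_t,\mu/2)$ from the root. The \emph{core} $X(C)$ is the set of visited vertices, ordered by first visit.
\item The new regions are the sets $C\setminus X(C)$.
\end{enumerate}
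\end{procedure}

Every core is connected and has at most $s$ vertices, for some $s=s(t,\delta)$. A non-isolated vertex that is never put into a core is a \emph{survivor}.

We define a tree $T=T(G)$ on $V(G)\cup\{o\}$, rooted at a new vertex $o$. Each core forms a downward path. The path $X(C)$ hangs from $o$ if $C$ belongs to the first step. Otherwise it hangs from the last vertex of $X(C')$, where $C'\supset C$ is the cluster of the previous step. A survivor is a leaf below the last core vertex of its last cluster, and an isolated vertex is a leaf below $o$. The height of $T$ is at most $D:=Ns+1$. We write $T_x$ for the subtree at $x$. If $x$ is the first vertex of $X(C)$, then $T_x$ has vertex set $C$.

Put $\theta:=\lceil4dD/\delta\rceil$. Let $G^\circ$ be the spanning subgraph of $G$ formed by the edges $uv$ such that $u$ is an ancestor of $v$ and $\deg(v)\le\theta$. \emph{Label} each vertex $v$ by the set of depths of its ancestors that are adjacent to $v$ in $G^\circ$, and label $o$ by $\emptyset$. The labelled tree determines $G^\circ$, and the labels come from a finite alphabet $\Sigma$.

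\begin{lemma}[Decomposition]\label{lem:decomp}
If $G$ is $K_t$-minor-free, then $\E\,|E(G)\setminus E(G^\circ)|\le\delta n$.
\end{lemma}

The proof is in Appendix~\ref{app:decomp}.

\subsection{Local access to the decomposition}

A \emph{tree algorithm} accesses a labelled rooted tree by queries. A query names the root or a previously revealed vertex $x$. It reveals a uniform vertex of $T_x$, all ancestors of that vertex, and the labels of these vertices. Like an explorer, the algorithm sees equalities between vertices but not their names.

\begin{lemma}[Local simulation]\label{lem:local}
For every tree algorithm with at most $Q$ queries and every $\eta>0$, there is an explorer with a bounded number of operations and the following property. On every sufficiently large $K_t$-minor-free graph $G$, its output is within distance $\eta$ of the output of the tree algorithm on the random tree $T(G)$.
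\end{lemma}

\begin{proof}
Here ``bounded'' means bounded in terms of $t,\delta,Q,\eta$. We first give access to the decomposition and then use it to answer tree queries.

\emph{Access to states.} Divide \textbf{Decompose} into a bounded number of \emph{stages}, each being one round of \textbf{Cluster} or one selection of cores. The \emph{state} of $v$ after a stage lists the ordered cores of the clusters that contained $v$ in completed steps. If $v$ is still in a region, the state also gives the root of its current cluster. Initial states need only one query, to check whether $v$ is isolated.

Consider an algorithm with a bounded number of operations, which may include queries for states after stage $i$. We show that it can be simulated, with any prescribed error, by an algorithm with a bounded number of operations that queries only states after stage $i-1$. Applying this to each stage in turn, from last to first, gives an explorer.

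Condition on the first $i-1$ stages. The random choices of stage $i$ are independent for different clusters. We make them when they are first needed and store them under the root of the cluster.

If stage $i$ selects cores, we run the required walks, testing membership in the cluster by state queries. This simulation is exact.

If stage $i$ is a round, we must find the target of the cluster $Y$ of a queried vertex. A sample from $\pi_Y$ followed by one call to $\RN$ lands in $Z$ with probability $e(Y,Z)/\vol(Y)$. In $h$ independent trials, the variances of the frequencies of all $Z$ sum to at most $1/h$. Fix $\zeta\in(0,1/2)$. By Chebyshev's inequality and Lemma~\ref{lem:mix}, a bounded number of operations estimates all $x(Y,Z)$ within $\zeta$, with probability at least $1-\zeta$. Unseen clusters get the estimate zero.

Suppose that the estimates are this accurate. A cluster with $x(Y,Z)<1/2$ has true and estimated score at most $1$, so it is irrelevant. There are at most $2/\gamma$ other clusters. Each gets its true score unless $x(Y,Z)+u_Y$ is within $\zeta$ of an integer, which has probability at most $2\zeta$. So we find the true target with probability at least $1-\zeta-4\zeta/\gamma$. The shift and the samples of $Y$ are fresh when $Y$ is first processed. A union bound over the processed clusters, with $\zeta$ small enough, completes the simulation.

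\emph{Answering tree queries.} We may now fix the outcome of \textbf{Decompose} and assume access to final states. The state of a vertex gives its ancestors and the clusters that contain it. Threshold-list recovery with threshold $\theta$ gives the labels, with any prescribed error.

A query at a leaf is trivial. A query at $o$ is answered by a uniform vertex of $G$, with error $1/(n+1)$. Now let $x\in X(C)$. Draw $v$ from $\pi_C$, approximately, by Lemma~\ref{lem:mix}. Keep $v$ if $v\in T_x$ and two calls to $\RN(v)$ agree. The calls agree with probability $1/\deg(v)$. So, for an exact draw, a kept vertex is uniform in $T_x$. The subtree $T_x$ is nonempty and misses fewer than $s$ vertices of $C$, so a vertex is kept with probability
\[
|T_x|/\vol(C)\ge|C|/(s\vol(C)).
\]
Call $C$ \emph{heavy} if $\vol(C)>A|C|$, for a constant $A$ chosen below. If $C$ is not heavy, a bounded number of trials answers the query with any prescribed error.

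It remains to show that queries in cores of heavy clusters are rare. The clusters of one step are disjoint, so at most $2dnN/A$ vertices lie in some heavy cluster. In an exact run of the tree algorithm, a fixed $v\in V(G)$ is among the first $i$ sampled vertices with probability at most $c_i/n$, where $c_0=0$ and $c_{i+1}=(D+1)c_i+1$. Indeed, a query at $x\ne o$ requires an earlier sample in $T_x$, so it is made with probability at most $c_i|T_x|/n$. It returns $v$ with probability at most $1/|T_x|$, and $v$ lies in at most $D$ such subtrees.

A query at $x\in X(C)$ requires an earlier sample in $C$. Hence some query is made in the core of a heavy cluster with probability at most $2dNc_Q/A$. We choose $A$ to make this less than $\eta/2$, and make all other errors sum to at most $\eta/2$.
\end{proof}

\section{Structural tools for trees of bounded height}\label{sec:trees}

This section assigns to every labelled tree a point of a compact space. Lemma~\ref{lem:estimate} shows that a tree algorithm can locate this point. The main result, Lemma~\ref{lem:regular}, shows that trees near one point are essentially blow-ups of one template.

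\subsection{Types}

All trees are rooted and labelled from $\Sigma$. Put $\Omega_{-1}:=\emptyset$. For $h\ge0$, let $\Omega_h$ be the product of $\Sigma$ with the space of Borel measures of mass at most one on $[0,1]\times\Omega_{h-1}$, under the weak topology. By induction $\Omega_h$ is compact and metrizable, and we fix a metric on it.

For a child $c$ of the root of $T$, its \emph{share} is $p_c:=|T_c|/|T|$. If $T$ has height at most $h$ and root label $\sigma$, its \emph{type} is
\[
\tp(T):=(\sigma,\nu_T)\in\Omega_h,\qquad
\nu_T:=\sum_cp_c\,\mathbf 1_{(p_c,\tp(T_c))},
\]
where $\mathbf 1_z$ is the unit point mass at $z$. The mass of $\nu_T$ is $1-1/|T|$, so the type determines $|T|$. It also determines the number of children of each size and type. By induction, it determines $T$ up to isomorphism.

\begin{lemma}[Estimating the type]\label{lem:estimate}
For all $h$ and $\eta>0$ there is a tree algorithm with a bounded number of queries that, on every tree $T$ of height at most $h$, outputs a point within $\eta$ of $\tp(T)$ with probability at least $1-\eta$.
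\end{lemma}

\begin{proof}
We use induction on $h$. The root label is revealed by any query. By compactness, it suffices to output a measure whose integrals against finitely many fixed continuous functions are close to those of $\nu_T$.

Sample $g$ uniform vertices of $T$. For each sample that lies in the subtree of a child $c$, put mass $1/g$ at $(p_c,\tp(T_c))$. The resulting measure has expectation $\nu_T$. By Hoeffding's inequality it is accurate enough for a value of $g$ independent of $T$. The test functions are uniformly continuous, so we may replace the points by good estimates. We estimate $p_c$ by further samples from $T$, and $\tp(T_c)$ by induction.
\end{proof}

\subsection{From types to templates}

A \emph{tree template} is a finite labelled rooted tree in which some edges are \emph{marked}. Its bags are the components left after deleting the marked edges, and contracting the bags gives the tree $R$. Each non-root bag has a weight, as in Definition~\ref{def:template}. Blow-ups and $k$-blow-ups are defined as before. They are now labelled trees, in which each copy of a bag hangs from the copy of the upper end of its marked edge.

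A $k$-blow-up consists of the root bag and of \emph{pieces}. The pieces fall into \emph{classes}, one for each marked edge leaving the root bag. The pieces of a class are $k$-blow-ups of the subtemplate below that edge.

We say that $T$ \emph{trims to $(\tau,k)$ with loss $\beta$} if some subtree of $T$ that contains the root and at least $(1-\beta)|T|$ vertices is a $k$-blow-up of $\tau$. A tree template $\tau$ is \emph{$\beta$-good} for $y\in\Omega_h$ if, for every $k$, every tree whose type is close enough to $y$ trims to $(\tau,k)$ with loss $\beta$.

\begin{lemma}[Regularity for trees]\label{lem:regular}
For every $y\in\Omega_h$ and $\beta\in(0,1)$, some tree template is $\beta$-good for $y$.
\end{lemma}

\begin{proof}
We use induction on $h$. Write $y=(\sigma,\nu)$ and $\Omega:=\Omega_{h-1}$. We may assume that $y$ is a limit of types of trees, since otherwise every template is good. We construct $\tau$ from $y$ and $\beta$ alone. We then show that, for every sequence of trees $T_i$ with $\tp(T_i)\to y$, all but finitely many $T_i$ trim to $(\tau,k_i)$ with loss $\beta$, for some $k_i\to\infty$. This implies the lemma.

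If $\nu$ has mass less than one, then the sizes $|T_i|$ are bounded. So $T_i$ is eventually the unique tree of type $y$. Take this tree, with no marked edges, as $\tau$. This covers $h=0$.

Now let $\nu$ have mass one, so that $|T_i|\to\infty$. Put $\beta':=\beta/4$. Choose $p_0\in(0,1)$ with
\[
\nu((0,p_0]\times\Omega)\le\beta'\quad\text{and}\quad\nu(\{p_0\}\times\Omega)=0 .
\]

\emph{Large children.} Restrict $\nu_{T_i}$ to shares $p>p_0$ and multiply it by $1/p$. The result is the counting measure of the pairs $(p_c,\tp(T_c))$ with $p_c>p_0$, and it has fewer than $1/p_0$ points. These measures converge weakly to the measure obtained from $\nu$ in the same way. The limit is therefore the counting measure of a finite list $(p_1,z_1),\dots,(p_r,z_r)$, which depends only on $\nu$ and $p_0$. For large $i$, the tree $T_i$ has exactly $r$ children of share greater than $p_0$. They can be numbered so that the $l$th has share tending to $p_l$ and type tending to $z_l$.

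By induction, let $\tau_l$ be $\beta'$-good for $z_l$. The $l$th subtree grows without bound, so $\tau_l$ has a marked edge. Trim this subtree to a $k_i$-blow-up of $\tau_l$, with $k_i\to\infty$. Each of its pieces has size $o(|T_i|)$. A class of weight $w$ has total size at least $((1-\beta')p_lw-o(1))|T_i|$.

\emph{Small children.} For a tree template $\tau'$, let $O(\tau',k)\subseteq\Omega$ be the union of all open sets $U$ such that every tree with type in $U$ trims to $(\tau',k)$ with loss $\beta'$. By induction, the Borel sets $\bigcap_kO(\tau',k)$ cover $\Omega$. There are countably many of them, because weights are rational.

By countable additivity and inner regularity, there are disjoint compact sets $F_1,\dots,F_g$ and tree templates $\tau'_1,\dots,\tau'_g$ such that
\[
F_j\subseteq\bigcap_kO(\tau'_j,k),\qquad
\nu_j:=\nu(\{0\}\times F_j)>0,\qquad
\sum_j\nu_j\ge\nu(\{0\}\times\Omega)-\beta' .
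\]
Here $g=0$ is allowed. Choose disjoint open sets $U_j\supseteq F_j$.

For fixed $k$, the set $[0,1/k)\times(U_j\cap O(\tau'_j,k))$ is open and contains $\{0\}\times F_j$. By the portmanteau theorem, its $\nu_{T_i}$-measure is at least $\nu_j-1/k$ for large $i$. Let $k=k_i$ tend to infinity slowly, and trim every child counted by this set. We obtain a class of pieces that are $k_i$-blow-ups of $\tau'_j$. Each has size $o(|T_i|)$, and their total size is at least $((1-\beta')\nu_j-o(1))|T_i|$.

\emph{Assembling the template.} Take a root with label $\sigma$. Attach each $\tau_l$ to it by an unmarked edge and each $\tau'_j$ by a marked edge. The new root bag consists of the root and the root bags of the $\tau_l$. Its classes are exactly those found above.

Each class $e$ has a positive guaranteed share, of the form $(1-\beta')p_lw$ or $(1-\beta')\nu_j$. These shares sum to at least $(1-\beta')(1-2\beta')>1-\beta$. Decrease them slightly to positive rationals $m_e$ whose sum still exceeds $1-\beta$, and give class $e$ the weight $m_e/\sum_{e'}m_{e'}$. This defines $\tau$.

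In $T_i$, keep the root bag and, from each class $e$, pieces of total size $(m_e+o(1))|T_i|$. This is possible because every piece has size $o(|T_i|)$. The root bag has bounded size. So for large $i$ the kept subtree has at least $(1-\beta)|T_i|$ vertices, and it is a $k'_i$-blow-up of $\tau$ with $k'_i\to\infty$.
\end{proof}

\section{From templates to testers}\label{sec:main}

We now prove the two parts of Theorem~\ref{thm:structure} and deduce Theorem~\ref{thm:main}.

\subsection{Blow-ups of one template look alike}

\begin{lemma}[Counting lemma]\label{lem:count}
Fix a template $\tau$ and an integer $q$. As $k\to\infty$, we have $\Delta_q(J,J')\to0$ uniformly over all $k$-blow-ups $J,J'$ of $\tau$.
\end{lemma}

\begin{proof}
We may assume that $R$ has more than one node. All $o(1)$ terms refer to $k\to\infty$ and are uniform over blow-ups and node copies. Call a vertex \emph{outer} if its bag belongs to a leaf of $R$, and \emph{inner} otherwise.

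The weights of the children of a node sum to one. Hence a copy $x$ of a non-leaf node carries only $o(|x|)$ vertices itself, and $J$ has $o(|V(J)|)$ inner vertices. Each has at most $|V(H)|$ neighbors in its own node copy and in the ancestors of that copy. So only $o(|V(J)|)$ edges join two inner vertices. By Lemma~\ref{lem:edits}, we may delete these edges.

For a leaf $b$ below a node $a$, let $w(a,b)$ be the product of the weights on the path from $a$ to $b$, excluding $a$. By induction along this path, a copy $x$ of $a$ has
\begin{equation}\label{eq:count}
\bigl(w(a,b)/|B_b|+o(1)\bigr)\,|x|
\end{equation}
copies of $b$ below it.

Consider the following experiment, which depends only on $\tau$. It maintains a tree of node copies, initially just the root $\rho$.
\begin{itemize}
\item To return a uniform vertex, choose a leaf $b$ with probability $w(\rho,b)$. Add a path of new copies from the root to a copy of $b$, and return a uniform vertex carried by that copy.
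\item To answer $\RN(u)$ for an outer vertex $u$, return a uniform neighbor among the vertices carried by its node copy and the ancestors of that copy.
\item To answer $\RN(u)$ for an inner vertex $u$ carried by a copy $x$ of $a$, consider the outer neighbors of its original in $H$. If there are none, return $\perp$. Otherwise choose one, say $v\in B_b$, with probability proportional to $w(a,b)/|B_b|$. Add a path of new copies from $x$ to a copy of $b$, and return the copy of $v$ that it carries.
\end{itemize}
We couple this experiment with a run on $J$. The second rule is exact. In the first and third rules, \eqref{eq:count} shows that the chosen vertex of $H$ has the right distribution up to $o(1)$. It remains to check that the real answer lies below a new child of $x$, where $x$ is the root in the first rule. The real answer is uniform in a set of $\Omega_\tau(|x|)$ vertices. At most $q$ children of $x$ have been met, and their subtrees carry at most $q|x|/k$ vertices. So the child is new with probability $1-o(1)$.

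Thus the transcripts on $J$ and on $J'$ are both within $o(1)$ of the transcript of the experiment.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}(a)]
Choose $\delta$ with $5q4^q\delta\le\eta/3$. Given $\tau$, choose $k$ so that the distance in Lemma~\ref{lem:count} is at most $\eta/3$. Apply Lemma~\ref{lem:edits} to $G$ and to $G'$, and use the triangle inequality.
\end{proof}

\subsection{Graphs that look alike share a template}

\begin{proof}[Proof of Theorem~\ref{thm:structure}(b)]
Enumerate the countably many templates, and suppose that the statement fails for $\delta$ and $\kappa$. Then for each $i$ there are $K_t$-minor-free graphs $G_i,G'_i$, with at least $i$ vertices and $\Delta_i(G_i,G'_i)\le1/i$, for which none of the first $i$ templates works.

Run \textbf{Decompose} with parameter $\delta/6$, and let $D$ be the resulting height bound. Call an outcome on an $n$-vertex graph \emph{good} if it loses at most $\delta n/2$ edges. By Lemma~\ref{lem:decomp} and Markov's inequality, an outcome is good with probability at least $2/3$.

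Let $\lambda_i$ be the distribution of $\tp(T(G_i))$ on $\Omega_D$, and let $\bar\lambda_i\le\lambda_i$ be the part that comes from good outcomes. Define $\lambda'_i$ and $\bar\lambda'_i$ for $G'_i$ in the same way. Pass to a subsequence along which the four sequences converge weakly, to $\lambda,\bar\lambda,\lambda',\bar\lambda'$.

\emph{The two limit distributions agree.} Fix $\eta>0$. Lemmas~\ref{lem:estimate} and~\ref{lem:local} give one explorer whose output, for all large $i$, is within Prokhorov distance $2\eta$ of $\lambda_i$ on $G_i$ and of $\lambda'_i$ on $G'_i$. Its number of operations is bounded. So for large $i$ its outputs on $G_i$ and $G'_i$ are within total variation distance $1/i$. As $\eta$ is arbitrary, $\lambda=\lambda'$.

\emph{A common type.} The measures $\bar\lambda$ and $\bar\lambda'$ have mass at least $2/3$, and both are at most the probability measure $\lambda$. Their supports therefore have a common point $y$.

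Put $\beta:=\delta/(8(D+1))$. By Lemma~\ref{lem:regular}, some tree template $\tilde\tau$ is $\beta$-good for $y$. Reading its labels as adjacencies to ancestors turns it into a template $\tau$ with the same bags and weights. This operation sends $k$-blow-ups of $\tilde\tau$ to $k$-blow-ups of $\tau$. Let $U$ be an open neighborhood of $y$ such that every tree with type in $U$ trims to $(\tilde\tau,\kappa(\tau))$ with loss $\beta$. For large $i$, both $\bar\lambda_i(U)$ and $\bar\lambda'_i(U)$ are positive. So each of $G_i$ and $G'_i$ has a good outcome with type in $U$.

\emph{Edit count.} Take one of these graphs, with $n$ vertices, and such an outcome. Delete the at most $\delta n/2$ lost edges and add $o$ as an isolated vertex. Then remove the at most $\beta(n+1)$ trimmed vertices. Descendants of trimmed vertices are trimmed, so every edge at a trimmed vertex joins some trimmed vertex to one of its ancestors. The number of edits is thus at most
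\[
\delta n/2+1+(D+1)\beta(n+1)\le\delta n
\]
for large $n$. The result is a $\kappa(\tau)$-blow-up of $\tau$. For large $i$, the template $\tau$ is among the first $i$, a contradiction.
\end{proof}

\subsection{The characterization}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $\cP$ is testable, and fix $\eps$. Take $q$ and $n_0$ from Lemma~\ref{lem:criterion}. Apply Theorem~\ref{thm:structure}(a) with $\eta=1/(2q)$ to obtain $\delta$ and, for each $\tau$, an integer $k$, which we may take to be at least $n_0$. Let $G\in\cP$ and $G'$ be as in the definition of scale invariance. Then $\Delta_q(G,G')<1/q$, so $G'$ is not $\eps$-far from $\cP$.

Conversely, suppose that $\cP$ is scale-invariant, and fix $\eps$. The definition gives $\delta$, which we may assume to be less than one, and an integer $\kappa(\tau)$ for each template. Take $q$ and $\mathcal T$ from Theorem~\ref{thm:structure}(b). Let $n_0$ be at least $q$ and at least $\kappa(\tau)$ for all $\tau\in\mathcal T$.

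Let $G,G'\in\cC$ have $n\ge n_0$ vertices each, with $G\in\cP$ and $\Delta_q(G,G')<1/q$. Then both are $\delta$-near $\kappa(\tau)$-blow-ups of one $\tau\in\mathcal T$. By scale invariance, $G'$ is not $\eps$-far from $\cP$. Lemma~\ref{lem:criterion} now gives a tester.
\end{proof}

\appendix

\section{Proof of the decomposition lemma}\label{app:decomp}

This appendix proves Lemma~\ref{lem:decomp}. We define a small set of bad edges for each step. We then show that a survivor must have a route through a bad edge, and use the load bound to count the survivors.

Two disjoint sets are \emph{adjacent} if an edge of $G$ joins them. An \emph{earlier core} of a cluster $C$ is the core of a cluster of an earlier step that contains $C$. An edge is \emph{bad at step $i$} if
\begin{itemize}
\item it is cut at the end of the clustering in step $i$, or
\item it joins a cluster $C$ of step $i$ to an earlier core of $C$ that is not adjacent to $X(C)$.
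\end{itemize}
Let $\mathrm{Bad}_i$ be the set of these edges.

\begin{claim}[Few bad edges]\label{cl:bad}
If step $i$ has level $j$, then $\E|\mathrm{Bad}_i|\le2\xi_jm$.
\end{claim}

\begin{proof}
Lemma~\ref{lem:cluster} bounds the first kind by $\xi_jm$. For the second kind, fix a cluster $C$ and an earlier core $X'$. If $e(C,X')<\mu\vol(C)$, this pair contributes at most $\mu\vol(C)$ edges.

Otherwise, the vertices of $C$ with a neighbor in $X'$ have $\pi_C$-measure at least $\mu$. By Lemma~\ref{lem:mix}, each walk that defines $X(C)$ ends at such a vertex with probability at least $\mu/2$. So $X(C)$ is nonadjacent to $X'$ with probability at most $\mu$. The expected contribution is again at most $\mu\vol(C)$.

Summing over at most $N$ earlier cores and over all $C$ gives at most $2N\mu m=\xi_tm\le\xi_jm$.
\end{proof}

Now fix an outcome of \textbf{Decompose}. For a survivor $v$, let $C_i$ be its cluster at step $i$, and put $X_i:=X(C_i)$. Since $C_{i+1}\subseteq C_i\setminus X_i$, the cores $X_1,\dots,X_N$ are pairwise disjoint.

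\begin{claim}[Survivors meet bad edges]\label{cl:minor}
Let $v$ be a survivor. For every step $a$ of level $j<t$, let $P^a$ be a walk in $G[C_a]$ from $v$ to the root of $C_a$, of length at most $\Lambda_j$. Then some $P^a$ uses an edge that is bad at a later step of the block that begins with $a$.
\end{claim}

\begin{proof}
Suppose not. We prove, by downward induction on $j$, that the steps of every block of level $j$ supply $t-j+1$ pairwise adjacent cores $X_i$. For $j=1$ these cores form a $K_t$ minor, a contradiction. The case $j=t$ is trivial.

Let $j<t$, let the block begin with step $a$, and write $P^a=(v_0,\dots,v_\ell)$ with $v_0=v$. For a step $i$ of the block, let $f(i)$ be the least index with $v_{f(i)}\in X_a\cup\dots\cup X_i$. It exists because $v_\ell\in X_a$, and it is positive because $v$ survives. The function $f$ is nonincreasing. Let $Y(i)$ be the core that contains $v_{f(i)}$.

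We show by induction on $i$ that $v_0,\dots,v_{f(i)-1}$ lie in $C_i\setminus X_i$, and that $X_i$ is adjacent to $Y(i-1)$ if $i>a$. For $i=a$ this is clear. For $i>a$, the vertices $v_0,\dots,v_{f(i-1)-1}$ lie in the region $C_{i-1}\setminus X_{i-1}$. No edge of $P^a$ is cut at step $i$, so they all lie in $C_i$. The next edge of $P^a$ joins $C_i$ to the earlier core $Y(i-1)$. It is not bad at step $i$, so $X_i$ is adjacent to $Y(i-1)$. Finally, the vertices before position $f(i)\le f(i-1)$ avoid $X_i$ by the definition of $f$.

The values of $f$ lie in $\{1,\dots,\Lambda_j\}$, so $f$ decreases at fewer than $\Lambda_j$ steps. The block has $\Lambda_j$ sub-blocks of level $j+1$. In one of them, $f(i)=f(i-1)$ at every step $i$. For the steps of this sub-block, $Y(i-1)$ is one fixed core $Y$, created in our block before the sub-block starts. Every core of the sub-block is adjacent to $Y$. By induction, the sub-block supplies $t-j$ pairwise adjacent cores, and we add $Y$ to them.
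\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:decomp}]
Let $S$ be the set of survivors. For every survivor and every step $a$, draw its route in its cluster of step $a$. By Claim~\ref{cl:minor}, one of these routes always meets an edge that is bad later in the block of $a$. The routes of a step of level $j$ put load at most $\Lambda_j$ on each edge. A step $i$ of level $j(i)$ is a later step of exactly one block of each level $1,\dots,j(i)-1$. A union bound, weighted by degrees, gives
\[
\vol(S)\le\sum_i(\Lambda_1+\dots+\Lambda_{j(i)-1})\,|\mathrm{Bad}_i|\le\sum_iN_{j(i)}|\mathrm{Bad}_i| .
\]
The last inequality holds because a sum of numbers that are at least two is at most their product.

Consider an edge that is never cut and has an end that is not a survivor. When one of its ends first enters a core $X(C)$, the other end lies in $C$. So the two ends are comparable in $T$. Hence at most $\sum_i|\mathrm{Bad}_i|+\vol(S)$ edges have incomparable ends. By Claim~\ref{cl:bad}, the expectation of this quantity is at most
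\[
\sum_{j=1}^tN_j\cdot2N_j\cdot2\xi_jm=\frac{\delta m}{2d}\le\frac{\delta n}2 .
\]
Every other lost edge joins a vertex of degree greater than $\theta$ to one of its ancestors. There are at most $2dn/\theta$ such vertices, so there are at most $2dDn/\theta\le\delta n/2$ such edges.
\end{proof}

\section{Partition properties}\label{app:partition}

This appendix verifies scale invariance for the properties in Corollary~\ref{cor:partition}. The \emph{profile} of an $r$-coloring is the vector that lists the size of each color class and the number of edges of each color pair.

\begin{proof}[Proof of Corollary~\ref{cor:partition}]
Fix a template $\tau$. Let $x$ be a copy of a node $a$ in a $k$-blow-up, and let $\chi$ color the bags strictly above $a$. Color the vertices carried by $x$ and its descendants in all possible ways. For each coloring, take the profile of these vertices and their incident edges, divided by $|x|$. We claim that, as $k\to\infty$, the set of these vectors converges in Hausdorff distance to a compact set $S(a,\chi)$, uniformly over blow-ups and copies.

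For a leaf, the set does not depend on the blow-up. For a non-leaf node, we use induction and put
\[
S(a,\chi):=\bigcup_{\chi'}\ \sum_{b\text{ child of }a}w(b)\operatorname{conv}S(b,\chi\cup\chi'),
\]
where $\chi'$ ranges over the colorings of $B_a$. The vertices carried by $x$, with the edges among them and to bags above, contribute $o(1)$. Once $\chi'$ is fixed, the subtrees of the children of $x$ can be colored independently. So every coloring gives a vector within $o(1)$ of $S(a,\chi)$. Conversely, by Carath\'eodory's theorem, a point of $\operatorname{conv}S(b,\chi\cup\chi')$ is a convex combination of boundedly many points of $S(b,\chi\cup\chi')$. Each child of $x$ has size $o(|x|)$. We can therefore divide the copies of $b$ among these points in the required proportions, up to $o(1)$. This proves the claim.

Applied at the root, the claim shows that all $k$-blow-ups of $\tau$ have nearly the same normalized profiles. Let $G,G'\in\cC$ have $n\ge k$ vertices and be $\delta$-near $k$-blow-ups of $\tau$, and let a partition of $G$ witness the property. For large $k$, the graph $G'$ has a partition whose profile differs from that of the witness by $O(\delta n)$. The implied constants here and below do not depend on $\tau$.

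Put $\sigma:=\min_i\sigma_i$. At most $\sigma n/2$ vertices of $G'$ have degree greater than $4d/\sigma$. For small $\delta$, we can thus match the class sizes of the witness by moving $O(\delta n)$ vertices of degree at most $4d/\sigma$. After this, deleting $O(\delta dn/\sigma)$ edges restores all the edge bounds. For $\delta$ small in terms of $\eps$, this is at most $\eps n$ edges. So the property is scale-invariant, and Theorem~\ref{thm:main} applies.
\end{proof}

\end{document}
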